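\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\dd}{\textnormal{d}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\vx}{\mathbf x}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}
\calclayout

\begin{document}
\title[Example of a quartic centre]{Example of a quartic centre that is neither Liouvillian integrable nor algebraically reversible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit planar vector field of degree four with a non-degenerate centre, and prove that it has neither a Liouvillian first integral nor an algebraic reversing symmetry. Hence \.Zo\l\k{a}dek's conjecture, that these two mechanisms produce all centres of polynomial vector fields, fails from degree four onwards.
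\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

The problem of deciding when an equilibrium of a planar polynomial vector field is a centre goes back to Poincar\'e. In each degree the answer is a finite set of algebraic conditions, and computer algebra has found them for many special families. Centres are also a standard starting point for constructing limit cycles, e.g.~\cite{CL07,Lun26}.

A list of conditions does not say why the orbits close up. Is there a short list of mechanisms that explains every centre?

For quadratic vector fields, Dulac \cite{Dul08} showed that one mechanism is enough: there is always a first integral in closed form. For polynomial Li\'enard equations the explanation is different, namely an algebraic symmetry that reverses time \cite{Chr99}. Both occur for cubic vector fields, and \.Zo\l\k{a}dek \cite{Zol94,Zol96} conjectured that there is no other mechanism. He had cubic systems chiefly in view. The conjecture for arbitrary degree, with the two mechanisms made precise as \emph{Liouvillian integrability} and \emph{algebraic reversibility} or \emph{reducibility}, is discussed in \cite{CL07,CS08,GL18}. We know of no earlier non-degenerate centre that has been shown to escape both.

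Here we give such a centre in degree four. Its first integral is a ratio of two periods of an algebraic curve of genus eight. Thus the general conjecture is false. The cubic case is not decided by our example.

\subsection{Background and description of the two mechanisms}
\label{sec:background}

We write a real polynomial vector field as $\dot x=P$, $\dot y=Q$, and put $\vx=(x,y)$ and $\omega=P\,\dd y-Q\,\dd x$. An equilibrium is a \emph{non-degenerate centre} if its eigenvalues are non-zero and purely imaginary and all nearby orbits are closed. We place it at the origin and extend everything to complex $\vx$. A complex curve is \emph{invariant} if $\omega$ restricts to zero on it. A holomorphic function is \emph{algebraic} if it is algebraic over $\C(x,y)$, and an \emph{algebraic arc} is a non-constant holomorphic map from a disc into an algebraic curve.

A function is \emph{Liouvillian} if it can be built from rational functions by finitely many algebraic operations, exponentials and integrations of closed forms. This includes the first integrals of Darboux type and their Schwarz--Christoffel and hyperelliptic variants. Singer \cite{Sin92} proved that if a polynomial vector field has a non-constant Liouvillian first integral, then there is a rational 1-form $\xi$, with complex coefficients, such that
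\begin{equation}
\dd\xi=0,\qquad \dd\omega=\xi\wedge\omega .
\label{eq:singer}
\end{equation}

A centre is \emph{algebraically reversible} if there is a real analytic involution near it, with algebraic components, that fixes it, sends orbits to orbits and reverses their direction. The word algebraic matters, since every non-degenerate centre has an analytic involution of this kind.

A centre is \emph{algebraically reducible} if there are a holomorphic germ $\Phi:(\C^2,0)\to\C^2$ with algebraic components and a holomorphic 1-form $\omega'$, non-zero at $\Phi(0)$, such that $\Phi^*\omega'$ is proportional to $\omega$ and not identically zero. \.Zo\l\k{a}dek's \emph{rationally reversible} centres are those for which $\Phi$ is a real rational map with a fold at the origin and $\omega'$ is polynomial.

\subsection{Results}

Our example is
\begin{equation}
\begin{split}
\dot x={}&1680(8x+3y)+13300x^2+4872xy-469y^2\\
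&+360x^3+405x^2y-290xy^2+11y^3\\
&+23x^3y-31x^2y^2-23xy^3-2y^4,\\[3pt]
\dot y={}&-1680(26x+8y)+5376x^2+18326xy+5320y^2\\
&-246x^3+2504x^2y-300xy^2-335y^3\\
&-2x^4+8x^3y+47x^2y^2-3xy^3-5y^4 .
\end{split}
\label{eq:principal}
\tag{\#}
\end{equation}
We prove (sections \ref{sec:first}--\ref{sec:limits}) that it has the following properties, where $\BB$ is a small ball about the origin in $\C^2$.

\begin{enumerate}[leftmargin=22pt,labelsep=3pt]
\item[\textbf{1.}] The origin is a non-degenerate centre, and on $\BB$ there is a holomorphic first integral $H$ with a non-degenerate critical point at the origin.
\item[\textbf{2.}] No invariant algebraic curve meets $\BB$.
\item[\textbf{3a.}] Every algebraic arc in $\BB\times\BB$ along which $H(\vx)=H(\vx')$ lies in the diagonal $\vx=\vx'$.
\item[\textbf{3b.}] The centre is not algebraically reversible.
\item[\textbf{3c.}] The centre is not algebraically reducible, and in particular not rationally reversible.
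\item[\textbf{4.}] Equation \eqref{eq:singer} has no rational solution, so there is no non-constant Liouvillian first integral.
\item[\textbf{5a.}] It is not a limit of vector fields of bounded degree for which \eqref{eq:singer} has solutions of bounded degree.
\item[\textbf{5b.}] It is not a limit of vector fields of bounded degree with an algebraically reversible centre at the origin, if the graphs of the involutions lie in algebraic surfaces of bounded degree.
\end{enumerate}

Properties 1, 3b, 3c and 4 disprove the conjecture. Properties 5a and 5b show that it cannot be repaired by admitting limits of the known families. Multiplying \eqref{eq:principal} by a power of $1+x$ gives a counterexample in every higher degree.

A similar structure appears in Baesens, Homs-Dones and MacKay \cite[Section 3.1]{BHM22}. Their analysis rests on a vector field on a cylinder that is Hamiltonian only on the universal cover, the Hamiltonian being multiplied by a constant after one turn. An extremum of such a Hamiltonian is still a centre, whereas a level curve can close up around the cylinder only if the monodromy fixes its level. Their vector field is both reversible and Liouvillian integrable. These two principles also apply to our example, where the monodromy group is not cyclic but a non-solvable group of M\"obius maps. The first principle then gives property 1. The second leads to property 2, and the other properties build on that.

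Foliations with first integrals of this kind are called transversely projective. The structure theorems of \cite{CoSi08,LPT16} suggest looking for them on quotients of polydiscs. Explicit planar examples coming from the bidisc were found by Mendes and Pereira \cite{MP05}, but a coordinate on the bidisc has no critical point. We instead immerse a cover of an open part of the plane in the \emph{tridisc}, so that a coordinate can have a critical point along the image. The immersion comes from sevenfold covers of curves of genus two, which were studied in \cite{Ell01,LO16}. Our curves lie over the line sections of a plane sextic. For sextics with dihedral covers of order $14$ see Degtyarev and Oka \cite{DO09}. These works guided the construction, but the proof does not use their results.

\section{First properties}
\label{sec:first}

\subsection{Linearisation at the origin}

The linear part of \eqref{eq:principal} is
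\[
1680\begin{pmatrix}8&3\\-26&-8\end{pmatrix},
\]
with eigenvalues $\pm1680\sqrt{14}\,i$. So the origin is a centre or a focus.

\subsection{A sextic curve and its line sections}
\label{sec:sextic}

Let $X,Y,Z$ be homogeneous coordinates on an auxiliary projective plane. To the point $(x,y)$ we associate the line $\ell=0$, where
\begin{equation}
\ell=aX+bY+cZ,\qquad (a,b,c)=(1+x,\ 16+y,\ -59-x-y).
\lab{eq:line}
\end{equation}
Note that $m=a+b+c=-42$ is constant. By \emph{cycling} we mean the substitution $X\to Y\to Z\to X$, $a\to b\to c\to a$. For the objects $q_j$, $G_j$, $u_j$ and $v_j$ below, cycling raises $j$ by one modulo $3$. The symbol $\cyc$ denotes the sum of an expression and its two cycled versions.

Define
\[
q_1=YZ-3XY+9ZX,\qquad G=Xq_1+(Y-3Z)q_2,\qquad G_1=G-2Xq_1 .
\]
Then $G=\cyc(9XY^2-3X^2Y)-25XYZ$ is unchanged by cycling, and
\begin{equation}
q_3-9q_1=28X(Y-3Z).
\label{eq:q3q1}
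\end{equation}
We define a sextic form $F$ by
\begin{equation}
9F=7G^2-q_1q_2q_3=7G_j^2-9q_j^2q_{j+1},\qquad j=1,2,3.
\label{eq:F}
\end{equation}
The second equality follows for $j=1$ from \eqref{eq:q3q1} and $G^2-G_1^2=4X(Y-3Z)q_1q_2$, and then for $j=2,3$ by cycling.

The conic $q_1=0$ meets $X(Y-3Z)=0$ only at vertices of the coordinate triangle. By \eqref{eq:q3q1} and cycling, any two of the $q_j$ have only these vertices as common zeros. By the definition of $G$, the same holds for $q_j$ and $G$. Hence, if $abc\neq0$, no two of $q_1,q_2,q_3,G$ have a common zero on the line $\ell=0$.

The $q_j$ span the same space as $YZ$, $ZX$ and $XY$. If $abc\ne0$ this space contains no non-zero multiple of $\ell$. So in that case the $q_j$ restrict to a basis of the quadratic forms on the line.

\subsubsection{Vector fields tangent to the sextic}
Put
\begin{align*}
\theta_1&=\cyc(13XY-3YZ+5ZX)\,\partial_X,\\
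\theta_2&=\cyc(37X^2Y+11X^2Z+63XY^2+18XZ^2-15Y^2Z)\,\partial_X ,
\end{align*}
and let $\theta_0=\cyc X\partial_X$. Multiplying out, with the expansion of $F$ in appendix \ref{app:identities}, gives
\begin{equation}
\begin{gathered}
\theta_1F=28(X+Y+Z)F,\qquad \theta_2F=F\cyc(126X^2+89XY),\\
\det(\theta_0,\theta_1,\theta_2)=-3F .
\end{gathered}
\label{eq:tangent}
\end{equation}

\subsection{The vector field as a sum over the roots}
\label{sec:roots}

Let $\mathcal I$ be the seven-dimensional space of cubic forms with no term in $X^3$, $Y^3$ or $Z^3$. In appendix \ref{app:identities} we write down a linear functional $\Lambda$ on $\mathcal I$, depending polynomially on $(x,y)$, which vanishes on
\begin{equation}
YZ\ell,\quad ZX\ell,\quad XY\ell,\qquad X\theta_1\ell,\quad Y\theta_1\ell,\quad Z\theta_1\ell,\qquad \theta_2\ell .
\label{eq:kernel}
\end{equation}
It is related to the form $\omega$ of \eqref{eq:principal} by
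\begin{equation}
\Lambda(q_1\,\dd\ell)=336\,m\,\omega,\qquad\text{where }\ \dd\ell=(X-Z)\,\dd x+(Y-Z)\,\dd y .
\label{eq:Lambda_omega}
\end{equation}

Let $\UU\subset\C^2$ be the set where $abc\,\Lambda(XYZ)\neq0$ and $F$ has six distinct zeros on the line $\ell=0$. It is Zariski open, and we check in appendix \ref{app:origin} that it contains the origin. From now on $(x,y)\in\UU$.

Parametrise the line by $p(t)=p_0+tp_1$, with $p_0,p_1\in\C^3$ and $F(p_1)\neq0$. Choose $\mathbf n\in\C^3$ with $\ell(\mathbf n)=1$, and put
\[
f(t)=F(p(t)),\qquad \nu(t)=DF_{p(t)}\,\mathbf n .
\]
Then $f$ has six simple roots $e_1,\dots,e_6$. For a cubic form $\varphi$ on the line we define
\begin{equation}
R(\varphi)=\sum_{i=1}^6\frac{\varphi(p(e_i))\,\nu(e_i)}{f'(e_i)^2}.
\label{eq:R}
\end{equation}
We proceed to show that $R$ is a non-zero multiple of $\Lambda$.

For $j=1,2$ write $\theta_j(p(t))=\alpha_j(t)\,\mathbf n+\beta_j(t)\,p_1+\gamma_j(t)\,p(t)$. Here $\alpha_j=(\theta_j\ell)\circ p$ has degree at most $j+1$, and $\beta_j$ has degree at most $j+2$. By \eqref{eq:tangent} and Euler's identity,
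\begin{equation}
\alpha_j\nu+\beta_jf'=0\ \text{ at each }e_i,\qquad
\alpha_1\beta_2-\alpha_2\beta_1=\kappa f,
\label{eq:alpha_beta}
\end{equation}
where $\kappa\ne0$ does not depend on $t$. We also recall that, for a polynomial $W$ of degree at most five, $\sum_i W(e_i)/f'(e_i)$ is the coefficient of $t^5$ in $W$ divided by the leading coefficient of $f$.

First, $R$ vanishes on $\theta_2\ell$, and on $L\,\theta_1\ell$ for every linear form $L$. Indeed, \eqref{eq:alpha_beta} turns \eqref{eq:R} into a sum of the kind just recalled, with $W=-\beta_2$ or $W=-(L\circ p)\beta_1$. Both have degree at most four.

Second, $\theta_1\ell$ and $\theta_2\ell$ have no common zero on the projective line. At such a zero $\theta_0,\theta_1,\theta_2$ would all lie in $\ker\ell$. So $F$ would vanish there, and the zero would be some $p(e_i)$. Then $\alpha_1,\alpha_2,\beta_1,\beta_2$ would all vanish at $e_i$, making it a double root of $f$. It follows that the cubics in the previous paragraph span a space of dimension three on the line.

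Third, $R\neq0$. Let $W$ be the polynomial of degree at most five with $W(e_i)=\nu(e_i)/f'(e_i)$. If $R=0$, then $\sum_i e_i^kW(e_i)/f'(e_i)=0$ for $k=0,1,2,3$, which forces $\deg W\le1$. Then $\alpha_jW+\beta_j$ has degree at most four and six roots, so it is zero for $j=1,2$. This contradicts the second equation in \eqref{eq:alpha_beta}.

The cubics on the line form a space of dimension four, so the three-dimensional space above is exactly $\ker R$. Since $abc\ne0$, the kernel of the restriction of $\mathcal I$ to the line is spanned by the first three forms in \eqref{eq:kernel}, and the restriction is therefore onto. So $\Lambda$ defines a non-zero functional on the cubics on the line. It vanishes on $\ker R$, hence it is a non-zero multiple of $R$. By \eqref{eq:Lambda_omega},
\begin{equation}
R(q_1\,\dd\ell)\ \text{ is }\ \omega\ \text{ times a nowhere zero factor.}
\label{eq:R_omega}
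\end{equation}

We note one more consequence. If $L$ is a linear form that is not a multiple of $\ell$, then
\begin{equation}
R(q_1L),\ R(q_2L),\ R(q_3L)\ \text{ are not all zero.}
\label{eq:not_all_zero}
\end{equation}
Otherwise $\ker R$ would consist of the multiples of $L$, because the $q_j$ are a basis of the quadratic forms on the line. Then $\theta_1\ell$ and $\theta_2\ell$ would both vanish at the zero of $L$.

\section{Hamiltonian on the universal cover}
\label{sec:hamiltonian}

\subsection{Sevenfold covers}

Let $C$ be the double cover $7w^2=9F$ of the line $\ell=0$, where $w$ has weight three and $X,Y,Z$ have weight one. It is a smooth curve of genus two, with hyperelliptic involution $\iota:w\mapsto-w$. By \eqref{eq:F},
\[
7(G_j-w)(G_j+w)=9q_j^2q_{j+1}.
\]
At the zeros of $q_j$ we have $w=\pm G\neq0$. So the divisor of $q_j$ on $C$ is $D_j+\iota D_j$, where $D_j$ has degree two and is the part on which $w=G$. Now $G_j=G$ at the zeros of $q_j$, and $G_j=-G$ at the zeros of $q_{j+1}$. Hence $w-G_j$ has divisor $2D_j+\iota D_{j+1}$, and
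\[
r_j=\frac{w-G_j}{q_{j+1}}
\]
has weight one and divisor $2D_j-D_{j+1}$. It follows that $r_1^4r_2^2r_3$ has weight seven and divisor $7D_1$.

We define $\widetilde C$ by adjoining $h_1$, of weight one, with
\[
h_1^7=r_1^4r_2^2r_3,
\]
and normalising. Thus we extract the seventh root of the function $r_1^4r_2^2r_3/X^7$, whose divisor is divisible by seven. So $\widetilde C\to C$ is unramified. It is also connected. Otherwise $D_1$ would be linearly equivalent to the divisor of $X$, so it would be canonical and hence invariant under $\iota$. But $D_1$ and $\iota D_1$ are disjoint. Therefore $\widetilde C$ has genus eight.

The same root can be extracted on the total space of the curves $C$ over $\UU$. So the curves $\widetilde C$ form a smooth projective family over $\UU$, with the automorphism $g:h_1\mapsto\zeta h_1$, where $\zeta=e^{2\pi i/7}$.

Put $h_2=h_1^2/r_1$ and $h_3=h_2^2/r_2$. Then $h_j$ and $q_j/h_j$ have weight one, and their divisors are the pull-backs of $D_j$ and $\iota D_j$. Hence
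\begin{equation}
\eta_j=h_j\frac{\dd t}{w},\qquad \eta_j^-=\frac{q_j}{h_j}\frac{\dd t}{w},
\label{eq:eta}
\end{equation}
with all forms evaluated at $p(t)$, are holomorphic differentials on $\widetilde C$. They are eigenvectors of $g^*$ with eigenvalues $\zeta^{k_j}$ and $\zeta^{-k_j}$, where $(k_1,k_2,k_3)=(1,2,4)$. Together with $\dd t/w$ and $t\,\dd t/w$ they are eight independent holomorphic differentials, and so a basis.

\subsection{Period ratios}
\label{sec:periods}

Let $V_j$ be the eigenspace of $g^*$ in $\mathrm H^1(\widetilde C,\C)$ with eigenvalue $\zeta^{k_j}$. By the Hodge decomposition it is spanned by the classes of $\eta_j$ and $\overline{\eta_j^-}$. So the Hermitian form $i\int\varphi\wedge\bar\psi$ has signature $(1,1)$ on $V_j$, and it is positive on $[\eta_j]$.

At the origin choose an orthogonal basis $\mathbf e_j,\mathbf e_j'$ of $V_j$ on which this form takes the values $1$ and $-1$. Transport it to nearby curves as constant cohomology classes. We can then write
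\begin{equation}
[\eta_j]=A_j\,(\mathbf e_j+H_j\,\mathbf e_j'),\qquad A_j\neq0,\quad |H_j|<1 .
\label{eq:Hj}
\end{equation}
The line spanned by $[\eta_j]$ does not depend on the parametrisation $p(t)$. So \eqref{eq:Hj} defines three holomorphic functions $H_1,H_2,H_3$ from the universal cover of $\UU$ to the unit disc $\D$.

Transport around a loop in $\UU$ gives an automorphism of $\mathrm H^1(\widetilde C,\mathbb Z)$ that commutes with $g^*$ and preserves the intersection form. It therefore changes each $H_j$ by an automorphism of $\D$.

The spaces $V_1,V_2,V_3$ are defined over $\mathbb Q(\zeta)$ and are Galois conjugate. An integral automorphism $M$ that commutes with $g^*$ has Galois conjugate matrices on them, in conjugate bases. Consequently,
\begin{equation}
\text{if $M$ is a scalar on one of the $V_j$, then it is a scalar on each of them.}
\label{eq:galois}
\end{equation}

\subsection{Variation of the periods}

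We compute $\dd H_j$ by the classical method of moving the branch points \cite{Rau59}. A tangent vector to $\UU$ changes $\ell$ to $\ell+\varepsilon L$, where $L$ is the value of $\dd\ell$ on that vector. Let $\delta$ denote the derivative at $\varepsilon=0$, with $t$ fixed. We can parametrise the moving line so that $\delta p(t)=-L(p(t))\,\mathbf n$. Then $\delta f=-(L\circ p)\,\nu$, so
\begin{equation}
\delta e_i=\frac{L(p(e_i))\,\nu(e_i)}{f'(e_i)} .
\label{eq:delta_e}
\end{equation}

Periods can be computed along paths whose projections to the $t$-sphere are fixed and avoid the $e_i$. So $\delta[\eta_j]$ is represented by the meromorphic differential $\delta\eta_j$, which has poles only over the $e_i$. At each of the seven points of $\widetilde C$ over $e_i$, take the local coordinate $\tau$ with $t=e_i+\tau^2$, and write
\[
\eta_j=(c_0+O(\tau))\,\dd\tau,\qquad \eta_j^-=(c_0^-+O(\tau))\,\dd\tau .
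\]
Since $\delta\tau=-\delta e_i/(2\tau)$, the differential $\delta\eta_j$ has a local primitive $-c_0\,\delta e_i/(2\tau)+O(1)$. The product of this primitive with $\eta_j^-$ has residue $-c_0c_0^-\,\delta e_i/2$. From \eqref{eq:eta} we have $\eta_j\eta_j^-=\frac79\,q_j\,\dd t^2/f$, so
\[
c_0c_0^-=\frac{28}{9}\,\frac{q_j(p(e_i))}{f'(e_i)} .
\]
By Riemann's bilinear relation, the intersection pairing of $\delta[\eta_j]$ with $[\eta_j^-]$ is $2\pi i$ times the sum of these residues, up to a sign convention. Using \eqref{eq:delta_e}, it is a fixed non-zero multiple of
\[
\sum_{i=1}^6\frac{q_j(p(e_i))}{f'(e_i)}\,\delta e_i=R(q_jL).
\]

On the other hand, the holomorphic differentials $\eta_j$ and $\eta_j^-$ have pairing zero. So by \eqref{eq:Hj} the same quantity is $A_j\,\delta H_j$ times the pairing of $\mathbf e_j'$ with $[\eta_j^-]$. This last pairing is non-zero, as otherwise $[\eta_j^-]$ would pair to zero with all of $V_j$, including its own complex conjugate. Hence
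\begin{equation}
\dd H_j\ \text{ is }\ R(q_j\,\dd\ell)\ \text{ times a nowhere zero factor.}
\label{eq:dHj}
\end{equation}

A non-zero value $L$ of $\dd\ell$ vanishes at $(1,1,1)$, so it is not a multiple of $\ell$. By \eqref{eq:not_all_zero} and \eqref{eq:dHj}, the map $(H_1,H_2,H_3)$ is therefore an \emph{immersion} into $\D^3$. We take the ball $\BB\subset\UU$ so small that it is injective on $\BB$.

\subsubsection{Checking property 1}
Put $H=H_1$. By \eqref{eq:R_omega} and \eqref{eq:dHj},
\begin{equation}
\dd H=\mu\,\omega,
\label{eq:hamiltonian}
\end{equation}
where $\mu$ is holomorphic and nowhere zero on the universal cover of $\UU$. Thus, on that cover, \eqref{eq:principal} is Hamiltonian for the form $\mu\,\dd x\wedge\dd y$. As its linear part is invertible, $H$ has a non-degenerate critical point at the origin.

If the origin were a focus, $H$ would be constant on a real neighbourhood of it, and so on $\BB$. Hence the origin is a centre, and property 1 holds. Appendix \ref{app:lyapunov} gives an independent check on the coefficients.

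\section{Invariant curves and symmetries}
\label{sec:symmetries}

\subsection{Maps to the disc with equal monodromy}
\label{sec:rigidity}

By a \emph{punctured surface} $\Sigma$ we mean a compact connected Riemann surface with finitely many points removed. We consider holomorphic maps from its universal cover to $\D$ that change by automorphisms of $\D$ under the deck transformations. The resulting homomorphism $\pi_1(\Sigma)\to\operatorname{Aut}\D$ is the \emph{monodromy}. We need two facts.

\begin{enumerate}[leftmargin=22pt,labelsep=3pt]
\item[(i)] Two such maps $\alpha,\beta$ with the same monodromy are equal, or are both constant.
\item[(ii)] Such a map with abelian monodromy group is constant.
\end{enumerate}

Rigidity statements of this kind are well known. We give a short proof, with a function of the type used by Diederich and Ohsawa \cite{DO85}. The quantity
\[
\Delta=\frac{(1-|\alpha|^2)(1-|\beta|^2)}{|1-\alpha\bar\beta|^2}\in(0,1]
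\]
is unchanged when one automorphism of $\D$ is applied to both maps. So it is a function on $\Sigma$. At a given point we may thus assume $\alpha=0$ and $\beta=r\in[0,1)$. In a local coordinate put $A=\alpha'$ and $B=\beta'/(1-r^2)$. For $\psi=-\log\Delta$ we find
\[
\partial\psi=r(B-A),\qquad \partial\bar\partial\psi=|A|^2+|B|^2-2(1-r^2)\operatorname{Re}(A\bar B).
\]
Therefore
\[
\partial\bar\partial\bigl(-\sqrt\Delta\bigr)=\tfrac12\sqrt\Delta\,\bigl(\partial\bar\partial\psi-\tfrac12|\partial\psi|^2\bigr)
=\tfrac12\sqrt\Delta\,\bigl((1-r^2)|A-B|^2+\tfrac12r^2|A+B|^2\bigr).
\]
So $-\sqrt\Delta$ is subharmonic and bounded. It extends subharmonically across the punctures, hence it is constant. If $\Delta\equiv1$ then $\alpha=\beta$. Otherwise $r>0$ at every point, and the last formula gives $A=B=0$ at every point. This proves (i).

For (ii), choose a non-trivial $\gamma\in\operatorname{Aut}\D$ that commutes with the monodromy group of $\alpha$. Any non-trivial element of the group will do, and if the group is trivial then any $\gamma\neq\mathrm{id}$ will do. Now $\gamma\circ\alpha$ has the same monodromy as $\alpha$. By (i), either $\alpha$ is constant or its values are fixed by $\gamma$. Since $\gamma$ fixes at most one point of $\D$, the map $\alpha$ is constant in both cases.

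\subsection{Lack of invariant algebraic curves}
\label{sec:no_curves}

Consider a non-constant holomorphic map from a punctured surface $\Sigma$ to $\UU$, and pull back the $H_j$ to the universal cover of $\Sigma$. We claim that \emph{none of the three is constant}.

Suppose that one of them is. Its monodromy group then fixes a point of $\D$, so it is abelian. By \eqref{eq:galois} the three monodromy homomorphisms have the same kernel, so all three groups are abelian. By (ii), all three functions are constant. This is impossible, because $(H_1,H_2,H_3)$ is an immersion.

Now suppose that an irreducible invariant algebraic curve meets $\UU$. The normalisation of its part in $\UU$ is a punctured surface, and $H$ is constant along it by \eqref{eq:hamiltonian}. This contradicts the claim. So no invariant algebraic curve meets $\UU$, which proves property 2. In particular, every rational first integral is constant.

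\subsection{Lack of algebraic symmetries}

\subsubsection{Checking property 3a}
Take an algebraic arc in $\BB\times\BB$ along which $H(\vx)=H(\vx')$. Let $\Sigma$ be the normalisation of the part in $\UU\times\UU$ of the irreducible algebraic curve containing it. This is a punctured surface with two maps $\vx,\vx':\Sigma\to\UU$, not both constant. Choose a base point on the arc, and continue the branches of the $H_j$ on $\BB$ from there. Then $H_1(\vx)=H_1(\vx')$ on the whole universal cover of $\Sigma$. By section \ref{sec:no_curves} this function is not constant. So neither map is constant, and neither is any $H_j(\vx)$.

Over $\BB$ we identify all the lattices $\mathrm H^1(\widetilde C,\mathbb Z)$ with the one at the origin. A loop in $\Sigma$ then gives two automorphisms $M,M'$ of this lattice, one through each map. They change the non-constant function $H_1(\vx)=H_1(\vx')$ in the same way, so $M^{-1}M'$ is a scalar on $V_1$. By \eqref{eq:galois} it is a scalar on $V_2$ and on $V_3$ too.

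Thus $H_j(\vx)$ and $H_j(\vx')$ have the same monodromy for each $j$, and by (i) they are equal. As $(H_1,H_2,H_3)$ is injective on $\BB$, we get $\vx=\vx'$ along the arc. This proves property 3a.

We will use the following consequence. Let $\sigma$ be a holomorphic map with algebraic components, from a connected open subset of $\BB$ to $\BB$. Its graph over a small disc in a generic line is an algebraic arc. So
\begin{equation}
H\circ\sigma=H\quad\Longrightarrow\quad\sigma=\mathrm{id}.
\label{eq:sigma}
\end{equation}

\subsubsection{Checking property 3b}
\label{sec:3b}
Let $\sigma$ be an algebraic reversing involution. It permutes the small closed orbits and preserves the order in which they are nested. An increasing involution of an interval is the identity, so $\sigma$ maps each of these orbits to itself. Hence $H\circ\sigma=H$, first at real points and then at complex ones. By \eqref{eq:sigma}, $\sigma$ is the identity, which reverses no orbit. This proves property 3b.

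\subsubsection{Checking property 3c}
Suppose that $\Phi$ and $\omega'$ are as in section \ref{sec:background}. Since $\omega'$ is non-zero at $\Phi(0)$, there are local coordinates $(s_1,s_2)$ centred there in which $\omega'$ is a multiple of $\dd s_1$. Then $s_1\circ\Phi$ is a non-constant holomorphic first integral of \eqref{eq:principal}.

By the Morse lemma there are coordinates in which $H-H(0)=z_1z_2$. A holomorphic first integral is annihilated by $z_1\partial_{z_1}-z_2\partial_{z_2}$, so it is a power series in $z_1z_2$. Thus $s_1\circ\Phi$ is a function of $H$, and $\Phi$ is a function of
\[
\Psi=(H,\ s_2\circ\Phi).
\]

A curve in the fibre of $\Phi$ through the origin would be algebraic. It would also be invariant, since it lies in a level set of a non-constant first integral. Property 2 excludes this. So $\Phi$, and hence $\Psi$, is a finite germ.

As $\dd H(0)=0$, the local degree of $\Psi$ is at least two. Two inverse branches of $\Psi$ near a regular value give a holomorphic map $\sigma\neq\mathrm{id}$ with $\Psi\circ\sigma=\Psi$. Then $H\circ\sigma=H$ and $\Phi\circ\sigma=\Phi$. The second equation makes $\sigma$ a branch of $\Phi^{-1}\circ\Phi$, so it is algebraic. This contradicts \eqref{eq:sigma} and proves property 3c.

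\section{Liouvillian first integrals}
\label{sec:liouville}

Suppose that \eqref{eq:singer} has a rational solution $\xi$. We show that the monodromy group of $H$ is then solvable over some non-empty Zariski open subset of $\UU$, and that this cannot happen. The first step is the usual comparison of two transverse structures, cf.~\cite{Sca97}.

\subsection{Schwarzian derivatives}

Write $\mathcal S(K)=(K_{xx}/K_x)_x-\frac12(K_{xx}/K_x)^2$ for the Schwarzian derivative in $x$, and $\mathcal S\phi$ for that of a function $\phi$ of one variable.

We first note that $\mathcal S(H)$ is rational. Choose $p_0,p_1$ to depend rationally on $(x,y)$. Then $[\eta_1]$ is an algebraic section of the cohomology bundle. The Gauss--Manin connection of a smooth projective family is algebraic \cite{KO68}, so the derivatives of $[\eta_1]$ in $x$ are algebraic sections too. They lie in the rank two bundle $V_1$, and $[\eta_1]$ and $\partial_x[\eta_1]$ are generically independent because $H_x\not\equiv0$. So $[\eta_1]$ satisfies a second order linear equation in $x$ with coefficients in $\C(x,y)$. By \eqref{eq:Hj}, $H$ is a ratio of two solutions of this equation, hence $\mathcal S(H)\in\C(x,y)$.

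Remove from $\UU$ the poles of $\xi$ and the zeros of $Q$. By \eqref{eq:singer} the form $e^{-\int\xi}\omega$ is closed. Its primitive $K$ is a first integral that changes by affine maps around loops. Also $K_x=-Qe^{-\int\xi}$ has a rational logarithmic derivative, so $\mathcal S(K)$ is rational. Locally $H=\phi(K)$ with $\phi'\neq0$, and the chain rule gives
\[
(\mathcal S\phi)(K)\,K_x^2=\mathcal S(H)-\mathcal S(K)=:E\in\C(x,y).
\]

If $E\equiv0$, then $H$ is a M\"obius function of $K$. So its monodromy group is conjugate to a group of affine maps.

If $E\not\equiv0$, remove its zeros as well. The form
\[
\sqrt E\,\omega/Q=\pm\sqrt{(\mathcal S\phi)(K)}\,\dd K
\]
is closed, and single-valued up to sign. Its primitive $J$ is a first integral that changes by maps $J\mapsto\pm J+\text{constant}$. Since $J_x^2=E$, the function $\mathcal S(J)$ is rational. Writing $H=\chi(J)$ locally, we get
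\[
(\mathcal S\chi)(J)=\frac{\mathcal S(H)-\mathcal S(J)}{E}.
\]
The left side is a first integral and the right side is rational. By section \ref{sec:no_curves} they are equal to a constant, which we write as $-k^2/2$. So $H$ is a M\"obius function of $J$ if $k=0$, and of $e^{kJ}$ otherwise. Its monodromy group is then conjugate to a group of maps $z\mapsto\pm z+\lambda$, or of maps $z\mapsto\lambda z^{\pm1}$.

In every case the monodromy group is solvable.

\subsection{Checking property 4}

Intersect the Zariski open set just obtained with a complex line that meets it. We get a punctured sphere $\Sigma$. On it $H$ is not constant, by section \ref{sec:no_curves}, and has a solvable monodromy group $\Gamma\subset\operatorname{Aut}\D$. By (ii), $\Gamma$ is not trivial.

The last non-trivial term of the derived series of $\Gamma$ is abelian and normal. Its common fixed set in the closed disc is therefore invariant under $\Gamma$, and consists of one interior point, two boundary points, or one boundary point.

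In the first case $\Gamma$ is abelian. In the second it has an abelian subgroup of index at most two, which is the monodromy group over a finite cover of $\Sigma$. Both contradict (ii).

In the third case replace $\D$ by the upper half-plane, with the fixed point at infinity. Then $\Gamma$ consists of maps $z\mapsto\lambda z+\lambda'$ with $\lambda>0$. Such a map moves every point a hyperbolic distance of at least $|\log\lambda|$. Near a puncture, $H$ lifts to a holomorphic function of $s$ in the upper half-plane, and the loop around the puncture becomes $s\mapsto s+1$. The hyperbolic distance from $s$ to $s+1$ tends to zero as $\operatorname{Im}s\to\infty$. So the Schwarz--Pick lemma gives $\lambda=1$ for this loop. Such loops generate $\pi_1(\Sigma)$, hence $\Gamma$ consists of translations. This again contradicts (ii).

Thus \eqref{eq:singer} has no rational solution. With Singer's theorem this proves property 4.

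\section{Limits of known centres}
\label{sec:limits}

In this section we consider a sequence of real polynomial vector fields of bounded degree whose coefficients converge to those of \eqref{eq:principal}. We denote their 1-forms by $\omega_k$.

\subsection{Checking property 5a}

Suppose that \eqref{eq:singer} holds for $\omega_k$ and a form $\xi_k$ whose numerator and denominator have bounded degree. Write $\xi_k=\alpha_k/(\varepsilon_kd_k)$, with $\alpha_k$ a polynomial 1-form, $d_k$ a polynomial and $\varepsilon_k\in\C$. Using any norm on coefficients, we can arrange that $\|d_k\|=1$ and $\max(\|\alpha_k\|,|\varepsilon_k|)=1$.

Along a subsequence these converge to $\alpha$, $d$ and $\varepsilon$. Then $\alpha/d$ is closed and $\varepsilon\,\dd\omega=(\alpha/d)\wedge\omega$. If $\varepsilon\neq0$, the form $\alpha/(\varepsilon d)$ solves \eqref{eq:singer}. If $\varepsilon=0$, then $\alpha/d=\rho\,\omega$ for a non-zero rational function $\rho$, and $-\dd\rho/\rho$ solves \eqref{eq:singer}. Both contradict property 4, so property 5a holds.

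\subsection{Checking property 5b}

Suppose that each vector field has a centre at the origin, reversed by an involution $\sigma_k$. Suppose also that the graph of $\sigma_k$ lies in an algebraic surface $\mathcal Z_k\subset\C^4$ of bounded degree.

We first need first integrals on a fixed ball. After convergent linear changes of coordinates and time, each linear part is $i(z_1\partial_{z_1}-z_2\partial_{z_2})$, with $z_2=\bar z_1$ on the real plane. For complex $|t|<7$ the flows satisfy, uniformly in $k$,
\[
\phi_k^t(z_1,z_2)=(e^{it}z_1,e^{-it}z_2)+O(|z_1|^2+|z_2|^2).
\]
On the part $|z_2|<2|z_1|$ of a small fixed ball, Rouch\'e's theorem gives a unique solution $t=t_k$ near $2\pi$ of $z_1\circ\phi_k^t=z_1$, and it is holomorphic. At real points it is the period, so $\phi_k^{t_k}$ is the identity on all of this part. The same construction works where $|z_1|<2|z_2|$, and by uniqueness the two agree on the overlap. Being bounded, $t_k$ extends across the origin. Then
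\[
I_k=\int_0^{t_k}(z_1z_2)\circ\phi_k^t\,\dd t=2\pi z_1z_2+\cdots
\]
is a holomorphic first integral. The $I_k$ converge uniformly to the corresponding integral for \eqref{eq:principal}, which is a locally invertible function of $H$. After shrinking $\BB$, the zero set of $I_k$ consists of two smooth curves $S_k^\pm$. These converge to curves $S^\pm$ that meet only at the origin.

As in section \ref{sec:3b}, $I_k\circ\sigma_k=I_k$. Moreover $\sigma_k$ reverses the orientation of the real plane, so it exchanges $S_k^+$ and $S_k^-$ near the origin. Let $\mathcal W_k$ be the irreducible component of $\mathcal Z_k\cap(\BB\times\BB)$ containing the germ of the graph of $\sigma_k$. Then $I_k(\vx)=I_k(\vx')$ on $\mathcal W_k$.

We use Bishop's theorem \cite{Bis64}: a sequence of analytic sets of a fixed pure dimension and locally bounded volume has a subsequence that converges to an analytic set of the same pure dimension. Here bounded degree gives bounded volume. So, along a subsequence, the projective closures of the $\mathcal Z_k$ converge to a surface, which is algebraic by Chow's theorem. The $\mathcal W_k$ converge to an analytic set $\mathcal W$ of pure dimension two inside it. On $\mathcal W$ we have $H(\vx)=H(\vx')$, and a generic point of $\mathcal W$ lies on an algebraic arc in $\mathcal W$. By property 3a, $\mathcal W$ is contained in the diagonal.

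However, $\mathcal W_k\cap(S_k^+\times S_k^-)$ has an irreducible component of positive dimension through the origin. This component is connected and not compact, so it meets a fixed small sphere about the origin of $\C^4$. In the limit we obtain a point of $\mathcal W\cap(S^+\times S^-)$ other than the origin. Such a point is off the diagonal. This contradiction proves property 5b.

\appendix

\section{Polynomial identities}
\label{app:identities}

The sextic \eqref{eq:F} expands as
\begin{align*}
F=\cyc\bigl(&7X^4Y^2+63X^4Z^2-42X^4YZ-39X^3Y^3\\
&+225X^3Y^2Z-311X^3YZ^2+97X^2Y^2Z^2\bigr).
\end{align*}

To define $\Lambda$, we treat $a,b,c$ as independent and put $m=a+b+c$. Let $u_1,v_1,\widehat P,\widehat Q$ be the quartic forms with the following coefficients.
\[
\begin{array}{l|rr|rr}
 & u_1 & v_1 & \widehat P & \widehat Q\\ \hline
a^4 & 351 & 15 & 3 & 24\\
a^3b & 369 & -754 & -1076 & 500\\
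a^3c & 2171 & 129 & 20 & 219\\
a^2b^2 & 129 & 224 & -8027 & 7391\\
a^2bc & 1320 & -1998 & -3399 & 2955\\
a^2c^2 & 3542 & 369 & 38 & 675\\
ab^3 & 15 & 402 & -4986 & 4758\\
ab^2c & 1015 & -503 & -3228 & 8875\\
abc^2 & 2047 & 850 & -486 & 4618\\
ac^3 & 567 & 351 & 12 & 729\\
b^4 & 0 & 81 & -810 & 783\\
b^3c & 270 & 108 & -1053 & 2979\\
b^2c^2 & 261 & 45 & -513 & 2454\\
bc^3 & 84 & 6 & -111 & 759\\
c^4 & 9 & 0 & -9 & 81
\end{array}
\]
Cycling gives $u_2(a,b,c)=u_1(b,c,a)$ and $u_3(a,b,c)=u_1(c,a,b)$, and likewise $v_2$ and $v_3$. The quintic form
\begin{align*}
T&=-(bu_1+cv_1)\\
&=-\cyc\bigl(351a^4b+15a^4c+369a^3b^2+129a^3c^2+1417a^3bc+1544a^2b^2c\bigr)
\end{align*}
is unchanged by cycling. We define $\Lambda$ by
\[
\Lambda(XYZ)=T,\qquad \Lambda(Y^2Z)=T+mu_1,\qquad \Lambda(YZ^2)=T+mv_1,
\]
and the cycled versions of these equations.

Then $\Lambda(YZ\ell)=m(T+bu_1+cv_1)=0$. Next,
\begin{align*}
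\theta_1\ell&=\cyc(-3a+13b+5c)\,YZ,\\
\theta_2\ell&=\cyc\bigl((-15a+37b+18c)\,Y^2Z+(63b+11c)\,YZ^2\bigr).
\end{align*}
So $\Lambda(Y\theta_1\ell)$ and $\Lambda(\theta_2\ell)$ are $m$ times the left sides of
\begin{align*}
15T+(-3a+13b+5c)\,u_1+(13a+5b-3c)\,v_3&=0,\\
114T+\cyc\bigl((-15a+37b+18c)\,u_1+(63b+11c)\,v_1\bigr)&=0 .
\end{align*}
Both identities follow from the table on multiplying out. By cycling, $\Lambda$ vanishes on all the forms \eqref{eq:kernel}.

When $m$ is constant we have $\Lambda(YZ\,\dd\ell)=m(u_1\,\dd b+v_1\,\dd c)$. Hence
\[
\Lambda(q_1\,\dd\ell)=m\bigl((9v_2-3u_3)\,\dd a+(u_1-3v_3)\,\dd b+(v_1+9u_2)\,\dd c\bigr)
=4m(\widehat P\,\dd b-\widehat Q\,\dd a),
\]
because the table gives
\[
4\widehat P=u_1-v_1-9u_2-3v_3,\qquad 4\widehat Q=v_1+9u_2-9v_2+3u_3 .
\]
Finally, substituting \eqref{eq:line} gives $\widehat P=84P$ and $\widehat Q=84Q$, where $P$ and $Q$ are the right sides of \eqref{eq:principal}. This proves \eqref{eq:Lambda_omega}.

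\section{The line corresponding to the origin}
\label{app:origin}

At the origin $(a,b,c)=(1,16,-59)$, so $abc\neq0$ and $T=-647\,740\,800\neq0$. The line is parametrised by $p(t)=(11+t,\ 3+11t,\ 1+3t)$. On it
\begin{gather*}
q_1=27t^2-46t+3,\qquad q_2=3t^2+1090t+299,\\
G_1=-3(7t^3-643t^2-367t+11).
\end{gather*}
By \eqref{eq:F}, $f=7(G_1/3)^2-q_1^2q_2$, so
\[
f\equiv4\,(t^6-t^5-2t^4-2t^3-t^2+t+1)\pmod{11}.
\]
Euclid's algorithm for $f$ and $f'$ modulo $11$ gives the monic remainders
\[
t^4+9t^2+7t+1,\qquad t^3+2t^2+4t+7,\qquad t^2+7t+9,\qquad t+1,\qquad 1 .
\]
So $f$ has degree six and non-zero discriminant. Hence the origin belongs to $\UU$.

\section{Lyapunov coefficient of the centre}
\label{app:lyapunov}

As a check that does not use the curves $\widetilde C$, we verify that the first Lyapunov coefficient of \eqref{eq:principal} vanishes. The divergence is
\[
P_x+Q_y=7\,(6418x+2216y+512x^2+30xy-185y^2)+O(|\vx|^3).
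\]
Its linear part can be removed by a time derivative:
\[
\frac{448\dot x-109\dot y}{240}-(P_x+Q_y)=\frac7{240}\,(644608x^2+19246xy-68456y^2)+O(|\vx|^3).
\]
The first Lyapunov coefficient is proportional to the mean of this quadratic form over an orbit of the linear part. The means of $x^2$, $xy$ and $y^2$ are in the ratio $3:-8:26$, and
\[
3\cdot644608-8\cdot19246-26\cdot68456=0 .
\]

\end{document}
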